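# The irregular Deligne–Simpson problem for $GL_N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the existence of an irreducible connection on a curve with prescribed formal types. The number of singular points, the slopes, the ramification and the formal monodromies are arbitrary. The condition is stated in the root system of an explicit graph. We also prove that the variety of solutions is irreducible, and we deduce a conjecture of Boalch. On the way we determine the dimension vectors of simple modules over the multiplicative preprojective algebra of any quiver.

## 1. Introduction

Let $X$ be a smooth connected projective complex curve with $r\ge1$ marked points. At each marked point fix a formal connection $M_j$ of rank $N\geq 1$ over $\mathbb C((z))$. The *Deligne–Simpson problem* asks whether there is an irreducible algebraic connection on the punctured curve with formal types $M_1,\dots,M_r$. The classical case is $X=\mathbb P^1$.

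### Previous results

For regular singularities, Crawley-Boevey [CB2] conjectured a root-theoretic answer. Sufficiency is due to Crawley-Boevey and Shaw [CBS]. Necessity is due to Crawley-Boevey and Hubery [CBH] and to Shu [S1], with another proof by Hennecart [He].

For irregular singularities, the following was known.

- Arinkin [A] gave an algorithm for the rigid case.
- Hiroe [Hi], following Boalch and Hiroe–Yamakawa, solved the additive variant (trivial bundle) for unramified types.
- On $\mathbb P^1$, the case of one regular and one isoclinic singularity is treated in [KLMNS, JY, KW]. The last two papers also cover other structure groups.
- Boalch [B1, Conjecture 11.4] conjectured the answer for one unramified pole of order at most three.

Generic tame character varieties are connected by Hausel, Letellier and Rodriguez-Villegas [HLRV]. Shu [S2] removed genericity, using a point count of Scognamiglio [Sc]. Point counts for some unramified wild varieties are in [HMW]. For multiplicative quiver varieties of general quivers, non-emptiness and connectedness are listed as open in [ST, §7].

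### New results

For a quiver $Q$ with vertex set $I$, loops allowed, put
$$\tau(\gamma)=\sum_v\gamma_v^2-\sum_a\gamma_{ta}\gamma_{ha},\qquad p=1-\tau .$$
Let $(\,,)$ be the symmetric form with $(\gamma,\gamma)=2\tau(\gamma)$. Roots are those of Kac [K]. The *fundamental region* consists of the nonzero $\gamma\ge0$ with connected support and $(\gamma,e_v)\le0$ for all $v$.

For a subgroup $\Gamma\subset\mathbb Z^I$, let $\Sigma(\Gamma)$ be the set of positive roots $\alpha\in\Gamma$ such that $p(\alpha)>\sum p(\beta_i)$ whenever $\alpha$ is a sum of two or more positive roots $\beta_i\in\Gamma$.

To a formal connection $M$ we attach, recursively, a tree with a base vertex and a vector $\alpha$.

**Legs.** Suppose $M$ is regular, possibly zero, with monodromy $h$. Choose $\zeta_1,\dots,\zeta_d\in\mathbb C^\times$, with $d\ge1$ and $\prod(h-\zeta_i)=0$. The tree is a path $u_0,\dots,u_{d-1}$ with base $u_0$, and $\alpha(u_i)=\operatorname{rk}\prod_{j\le i}(h-\zeta_j)$.

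**Combs.** Otherwise choose an exponential factor of maximal slope $s=k/n$, in lowest terms, with leading term $az^{-s}$. By the Levelt–Turrittin theorem,
$$M=M'\oplus\pi_*\big(\mathcal E^{aw^{-k}}\otimes M''\big),\qquad \pi(w)=w^n. \tag{1.1}$$
The second summand collects the factors whose leading term is Galois conjugate to $az^{-s}$.

Take a path $v_0,\dots,v_n$. For $1\le i\le n$, attach $\lfloor is\rfloor-\lfloor(i-1)s\rfloor$ new vertices, called *teeth*, to $v_i$. Identify $v_0$ with the base of the tree of $M'$, and one tooth at $v_n$ with the base of the tree of $M''$. The new base is $v_n$. Put $\alpha(v_i)=\operatorname{rk}M'+i\operatorname{rk}M''$, and $\alpha=\operatorname{rk}M''$ on each tooth.

The recursion ends because each step removes a monomial from the exponential factors.

Let $Q$ be obtained by identifying the bases of the trees of $M_1,\dots,M_r$ and adding one loop there for each handle of $X$. Let $L\subset\mathbb Z^I$ consist of those $\gamma$ for which, on each comb, the $n$ differences $\gamma(v_i)-\gamma(v_{i-1})$ and the $k$ values at the teeth have a common value $m$. With the convention $\gamma(u_d)=0$, define $\det:L\to\mathbb C^\times$ by
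$$\det\gamma=\prod_{\rm combs}(-1)^{(n-1)m}\ \prod_{\rm legs}\ \prod_{i=1}^d\zeta_i^{\gamma(u_{i-1})-\gamma(u_i)}.$$

**Theorem 1.** *An irreducible connection with formal types $M_1,\dots,M_r$ exists if and only if $\alpha\in\Sigma(\ker\det)$. In that case the Stokes data of such connections form a smooth irreducible variety of dimension $2p(\alpha)$.*

For example, take rank two on $\mathbb P^1$ with one singularity and exponential factor $z^{-k/2}$, $k$ odd. Then $p(\alpha)=(k-3)/2$. The value $k=1$ is impossible, $k=3$ gives the Airy equation, and $k=5$ gives the Painlevé I surface.

**Theorem 2.** *Let $Q$ be any quiver and $\xi\in(\mathbb C^\times)^I$. The multiplicative preprojective algebra $\Lambda^\xi$ has a simple module of dimension vector $\alpha$ if and only if $\alpha$ lies in $\Sigma_\xi:=\Sigma(\{\gamma:\xi^\gamma=1\})$. In that case its variety of $\alpha$-dimensional representations is irreducible.*

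Boalch's conjecture is deduced in §7. We do not use the solution of the tame problem.

### Method

The key idea comes from [HLRV]. One counts points with the characters of $GL_n(\mathbb F_q)$, takes the logarithm of the generating series, and shows that its extreme coefficient is $1$. In §§2–3 we do this for every quiver. In §§4–5 we embed arbitrary Stokes data as an open subset of a variety of $\Lambda^\xi$-modules.

The leading coefficient gives irreducibility. The constant coefficient shows that the open subset is non-empty for generic parameters, because its complement counts to zero modulo the characteristic. The logarithm then transfers non-emptiness to all parameters (§6).

Some other ideas are borrowed. Proposition 4 extends Scognamiglio's formula [Sc]. Using connectedness to exclude simple modules is Shu's idea [S1]. Move (I) below is a variant of the unfolding in [HY], and move (F) is the pinching of a crossing familiar from Legendrian knot theory. Affine-space strata like those in §6 occur in [Me].

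## 2. Counting modules

A $\Lambda^\xi$-module consists of finite-dimensional spaces $V_v$ and, for each arrow, maps $a:V_{ta}\to V_{ha}$ and $b:V_{ha}\to V_{ta}$ with $1+ab$ invertible. At each vertex $v$, the product of the factors $1+ab$ with $ha=v$ and $(1+ba)^{-1}$ with $ta=v$, in a fixed order, must equal $\xi_v$.

Let $\mathrm{Rep}_\alpha$ be the representation variety, and put $d_\alpha=\sum\alpha_v^2-1+2p(\alpha)$. We use the following results [CBS, 1.5–1.8, 1.10, 1.11]. The first three hold over any field.

- **(C1)** Modules $E,F$ of dimension vectors $\beta,\gamma$ satisfy $\xi^\beta=1$ and
$$\dim\operatorname{Ext}^1(E,F)=\dim\operatorname{Hom}(E,F)+\dim\operatorname{Hom}(F,E)-(\beta,\gamma).$$
- **(C2)** If $v$ is loop-free and $\xi_v\ne1$, the module categories for the characters $\xi$ and $\xi\circ s_v$ are equivalent. The equivalence acts on dimension vectors by the reflection $s_v$.
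- **(C3)** The dimension vector of a simple module is a positive root.
- **(C4)** Every geometric component of $\mathrm{Rep}_\alpha$ has dimension at least $d_\alpha$. The simple locus is smooth of dimension $d_\alpha$.
- **(C5)** Over $\mathbb C$, if $\alpha\in\Sigma_\xi$, the simple locus is dense.

For a groupoid, $\#$ denotes $\sum1/|\mathrm{Aut}|$, summed over isomorphism classes.

To *specialise* complex parameters means to map a finitely generated ring containing them to a finite field of large characteristic. We may preserve any finite list of equations and inequations. We may also preserve the dimensions and numbers of geometric components of finitely many varieties.

**Lemma 3.** *Let $b:V\to V'$, $g\in GL(V)$ and $g'\in GL(V')$. There is a map $a$ with $g=1+ab$ and $g'=1+ba$ if and only if $bg=g'b$, $g=1$ on $\ker b$, and $g'=1$ on $\operatorname{coker}b$. The choices of $a$ then form a torsor under $\operatorname{Hom}(\operatorname{coker}b,\ker b)$.*

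*Proof.* The conditions are clearly necessary. Given them, $ab=g-1$ defines $a$ on $\operatorname{im}b$. On a complement, $a$ is any lift of $g'-1$ through $b$. ∎

Write $s_{\lambda/\nu}$ for the skew Schur function evaluated at $(q^{-1/2},q^{-3/2},\dots)$. Summing over tuples of partitions, set
$$\Omega(q;T)=\sum_{(\lambda_v)}\prod_v s_{\lambda_v}^2T_v^{|\lambda_v|}\prod_a\frac{\sum_\nu s_{\lambda_{ha}/\nu}\,s_{\lambda_{ta}/\nu}}{s_{\lambda_{ha}}\,s_{\lambda_{ta}}}.$$
Define $U_\beta,K_\beta,P_\beta\in\mathbb Q(q)$ by
$$\log\Omega=\sum_{\beta>0}\sum_{m\ge1}\frac{U_\beta(q^m)}mT^{m\beta},\qquad K_\beta=(q-1)U_\beta,\qquad P_\beta=(q-1)q^{-\tau(\beta)}K_\beta .$$

**Proposition 4.** *Let $\mathfrak M_\alpha$ be the groupoid of $\alpha$-dimensional $\Lambda^\xi$-modules over $\mathbb F_q$, and put $Z=\sum_\alpha q^{\tau(\alpha)}\#\mathfrak M_\alpha T^\alpha$. Then*
$$\log Z=\sum_{\beta>0,\ \xi^\beta=1}\ \sum_{m\ge1}\frac{K_\beta(q^m)}mT^{m\beta}. \tag{2.1}$$

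*Proof.* Put $G_n=GL_n(\mathbb F_q)$. We recall its character theory from [Z] and [Mac, Ch. IV].

Under parabolic induction $\circ$ and parabolic restriction, the characters of all the $G_n$ form a tensor product of Hopf algebras of symmetric functions. There is one factor for each cuspidal character $c$, which lives on some $G_{d_c}$ and has a central character $\omega_c$. Irreducible characters are products $\chi=\prod\chi_c$ of Schur functions.

The function $D(\chi)=q^{n^2/2}\chi(1)/|G_n|$ is multiplicative. If $\chi_c$ corresponds to $\lambda$, then its central character is $\omega_c^{|\lambda|}$, and $D(\chi_c)$ is $s_\lambda$ with $q$ replaced by $q^{d_c}$.

The joint distribution of $(1+ab,1+ba)$ is invariant under conjugating each entry separately, even for a loop. Frobenius' formula therefore gives
$$\#\mathfrak M_\alpha=\sum_{(\chi_v)}\prod_v\frac{\chi_v(1)^2}{\omega_{\chi_v}(\xi_v)|G_{\alpha_v}|^2}\prod_{\rm arrows}\frac{\sum_{a,b}\chi_{h}(1+ab)\overline{\chi_{t}(1+ba)}}{\chi_h(1)\chi_t(1)}.$$

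Write the parabolic restriction of $\chi$ as $\sum_\rho(\chi/\rho)\otimes\rho$. Stratify by the rank $j$ of $b$ and apply Lemma 3. For characters $\chi,\chi'$ of $G_n,G_{n'}$ this gives
$$\begin{aligned}\frac{\sum_{a,b}\chi(1+ab)\overline{\chi'(1+ba)}}{|G_n||G_{n'}|}&=\sum_j\sum_{\rho\in\operatorname{Irr}G_j}q^{(n-j)(n'-j)}\frac{(\chi/\rho)(1)\,(\chi'/\rho)(1)}{|G_{n-j}||G_{n'-j}|}\\&=q^{-(n-n')^2/2}\sum_\rho D(\chi/\rho)D(\chi'/\rho).\end{aligned}$$
Substituting and factoring over the cuspidals, we obtain
$$Z=\prod_c\Omega\big(q^{d_c};(\omega_c(\xi_v)^{-1}T_v^{d_c})_v\big).$$
So in $\log Z$ the term $U_\beta(q^m)T^{m\beta}/m$ is multiplied by $\sum_{d_c\mid m}d_c\,\omega_c(\xi^\beta)^{-m/d_c}$.

Cuspidals with $d_c\mid m$ correspond to Frobenius orbits of characters of $\mathbb F_{q^m}^\times$. The orbit has size $d_c$, and its members restrict to $\omega_c^{m/d_c}$ on $\mathbb F_q^\times$. The multiplier is therefore $q^m-1$ if $\xi^\beta=1$, and $0$ otherwise. ∎

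Call $\xi$ *generic* for $\alpha$ if $\xi^\alpha=1$ and $\xi^\beta\ne1$ for $0<\beta<\alpha$. Such parameters exist for infinitely many $q$, by specialising a complex character with kernel $\mathbb Z\alpha$. For them,
$$\#\mathfrak M_\alpha=P_\alpha(q)/(q-1). \tag{2.2}$$

**Proposition 5.** *If $\alpha$ is not a root, then $P_\alpha=0$. If $\alpha$ is a positive root, then $P_\alpha\sim q^{2p(\alpha)}$ as $q\to\infty$, and $P_\alpha(0)=1$.*

*Proof.* Replacing $q$ by $q^{-1}$ negates all the specialised power sums. It therefore sends $s_{\lambda/\nu}$ to $(-1)^{|\lambda/\nu|}s_{\lambda'/\nu'}$ and fixes $\Omega$. Hence $P_\alpha(q)=q^{2p(\alpha)}P_\alpha(q^{-1})$, and it suffices to study $q\to\infty$.

If $v$ is loop-free, then $P_{e_v}=1$. For $\alpha\ne e_v$, (C2) and (2.2) give $P_\alpha=P_{s_v\alpha}$, read as $0$ if $s_v\alpha\not\ge0$. If the support of $\alpha$ is disconnected, the restriction of $\Omega$ to it factors, so $P_\alpha=0$. It remains to prove $U_\alpha\sim q^{-\tau(\alpha)}$ for $\alpha$ in the fundamental region.

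The top term of $s_{\lambda/\nu}$ comes from the unique tableau whose columns read $1,2,\dots$. Its degree is $-\frac12\sum_j(\lambda'_j-\nu'_j)^2$. Thus $\nu=\lambda\cap\mu$ strictly dominates in $\sum_\nu s_{\lambda/\nu}s_{\mu/\nu}$. It follows that the summand of $\Omega$ indexed by $(\lambda_v)$ has leading term
$$q^{-\sum_j\tau(\beta_j)},\qquad \beta_j=(\lambda'_{v,j})_v .$$

We now use Kac's identity. For $\beta=(r_v\alpha_v)_v$ with $0\le r_v\le1$, expansion gives
$$(\beta,\alpha-\beta)=\sum_vr_v(1-r_v)\alpha_v(\alpha,e_v)-\sum_a\alpha_{ta}\alpha_{ha}(r_{ta}-r_{ha})^2\le0. \tag{2.3}$$
For $0<\beta<\alpha$, equality holds exactly when $\tau(\alpha)=0$ and $\beta$ is proportional to $\alpha$. For any decomposition $\alpha=\sum\beta_j$ we get
$$\tau(\alpha)-\sum\tau(\beta_j)=\tfrac12\sum(\beta_j,\alpha-\beta_j)\le0 .$$

By Möbius inversion, $U_\alpha=\sum_{m\mid\alpha}\frac{\mu(m)}m[T^{\alpha/m}]\log\Omega(q^m;T)$.

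If $\tau(\alpha)<0$, the terms with $m\geq2$ have degree at most $-\tau(\alpha)/m$. For $m=1$, only the single tuple $\lambda_v=(1^{\alpha_v})$ reaches degree $-\tau(\alpha)$. This proves the claim in that case.

If $\tau(\alpha)=0$, write $\alpha=m\delta$ with $\delta$ indivisible. The terms of degree $0$ come from tuples whose columns $\beta_j$ are multiples of $\delta$. These have generating function $\prod_{j\geq1}(1-T^{j\delta})^{-1}$, which gives $U_{m\delta}\sim1$. ∎

## 3. Proof of Theorem 2

Throughout, we specialise without changing the set of $0<\beta\le\alpha$ with $\xi^\beta=1$. By Proposition 5, $K_\beta\sim q^{p(\beta)}$ for roots $\beta$, and $K_\beta=0$ otherwise.

**Sufficiency.** Let $\alpha\in\Sigma_\xi$ and exponentiate (2.1). A decomposition $\alpha=\sum m_i\beta_i$ contributes degree $\sum m_ip(\beta_i)$, so the term $K_\alpha$ dominates. Hence $|\mathrm{Rep}_\alpha(\mathbb F_q)|\sim q^{d_\alpha}$.

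By the Lang–Weil estimate and (C4), $\mathrm{Rep}_\alpha$ is non-empty and irreducible. By (C5) it contains simple modules.

**Necessity.** Suppose a simple module has dimension vector $\alpha\notin\Sigma_\xi$. Choose such a pair $(\xi,\alpha)$ with $\sum\alpha_v$ minimal. By (C1) and (C3), $\alpha$ is a root with $\xi^\alpha=1$. It is therefore not a coordinate vector.

Suppose $(\alpha,e_v)>0$, so that $v$ is loop-free. If $\xi_v=1$, there is a simple module of dimension $e_v$, and (C1) gives an Ext group of negative dimension. If $\xi_v\neq1$, then (C2) gives a smaller counterexample, since $s_v$ permutes the positive roots other than $e_v$.

So $\alpha$ lies in the fundamental region. Restrict $Q$ to its support. There is a nontrivial decomposition $\alpha=\sum\beta_i$ with $\sum p(\beta_i)\ge p(\alpha)$. After refining it, we may assume that all $\beta_i\in\Sigma_\xi$.

*Case 1: $\tau(\alpha)<0$.* We use [CB1, Theorem 8.1] with parameter $0$. It shows that a vector of the fundamental region outside $\Sigma(\mathbb Z^I)$ either has extended Dynkin support and $\tau=0$, or has a coordinate equal to $1$. So $\alpha_v=1$ for some $v$.

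Let $R\subset\mathrm{Rep}_\alpha$ be the open set of modules generated by $V_v$. Any module with $\dim V_v=1$ has a unique submodule $E$ generated by $V_v$. The quotient $F$ vanishes at $v$, so $\operatorname{Hom}(E,F)=0$. By (C1), the extensions of $F$ by $E$ contribute
$$\frac{q^{-(\dim E,\dim F)}}{|\mathrm{Aut}\,E|\,|\mathrm{Aut}\,F|}$$
to the groupoid count.

Hence the part of $Z$ linear in $T_v$ is $Z|_{T_v=0}$ times the corresponding series for the modules $E$. The latter series is thus the part of $\log Z$ linear in $T_v$, and its coefficient of $T^\alpha$ is $K_\alpha$. As before, $R$ is irreducible.

Now $R$ contains a simple module. So its image in the affine quotient of $\mathrm{Rep}_\alpha$ has irreducible closure of dimension $2p(\alpha)$, and the non-simple points of this closure have smaller dimension.

We claim that this image contains $\bigoplus S_i$ for all simple modules $S_i$ of dimensions $\beta_i$. Start with the $S_i$ that is nonzero at $v$. Suppose $E$ is generated by $V_v$, and its composition factors are some but not all of the $S_i$. By (2.3), $(\dim E,\alpha-\dim E)<0$. So (C1) gives $\operatorname{Ext}^1(E,S_i)\ne0$ for some unused $i$. A nonsplit extension of $E$ by $S_i$ is again generated by $V_v$, and the claim follows by induction.

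These direct sums form a family of dimension $2\sum p(\beta_i)\ge2p(\alpha)$, a contradiction.

*Case 2: $\tau(\alpha)=0$.* Now $Q$ is extended Dynkin and $\alpha$ is a multiple of its null root $\delta$. Some $\beta_i$ must be imaginary. So $\alpha=h\gamma$ with $h\ge2$, where $\gamma=l\delta$ and $l$ is the order of $\xi^\delta$.

Let $\xi$ vary in the torus coset on which $\xi^\delta$ is constant. The module relations amount locally to $\sum\alpha_v^2-1$ equations, because the determinant relation is automatic. By (C4), the fibres along the simple locus have the expected dimension. So that locus dominates the coset, and we may assume that $\xi$ has kernel $\mathbb Z\gamma$. By minimality, there is no simple module of dimension $j\gamma$ with $1<j<h$.

Specialise, and consider modules of dimension at most $\alpha$. By (C1), non-isomorphic simple modules have no extensions. The simple modules are of two kinds:

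- the closed points of the smooth moduli surface $S$ of $\gamma$-dimensional modules;
- absolutely simple modules of dimension $\alpha$, say $n(q)$ of them.

Let $O\cong\mathbb F_{q^d}[[x,y]]$ be the completed local ring of $S$ at a closed point. By Lang's theorem and Hensel's lemma there is a universal module over $O$. Tensoring with it gives an exact functor from $O$-modules of finite length to $\Lambda^\xi$-modules.

This functor is bijective on $\operatorname{Hom}$ and $\operatorname{Ext}^1$ of the residue field with itself, the latter being the tangent space of $S$. By induction on length it is fully faithful, and so it is injective on every $\operatorname{Ext}^1(E,F)$. On both sides this group has dimension $\dim\operatorname{Hom}(E,F)+\dim\operatorname{Hom}(F,E)$. The functor is therefore an equivalence onto the modules built from the given simple module.

By [FF], the $O$-modules of finite length satisfy
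$$\sum_E\frac{y^{\operatorname{length}E}}{|\mathrm{Aut}\,E|}=\prod_{i,j\ge1}(1-q^{-di}y^j)^{-1}.$$
Multiply over the closed points of $S$ and use $|S(\mathbb F_{q^m})|=P_\gamma(q^m)$. Up to and including the term $T^\alpha$, we find
$$\log Z=\sum_{m,j\geq1}\frac{P_\gamma(q^m)}{m(q^m-1)}T^{mj\gamma}+\frac{n(q)}{q-1}T^\alpha .$$
Compare this with (2.1) over all finite extensions of the field. We obtain $P_{j\gamma}=P_\gamma$ for $j<h$, and then $n(q)=P_\alpha(q)-P_\gamma(q)$. By Proposition 5 this is $O(q)$. But the simple modules of dimension $\alpha$ form a non-empty surface, which contradicts Lang–Weil. ∎

## 4. Stokes data

### Fronts

A *front* is a finite covering of $S^1=\mathbb R/2\pi\mathbb Z$ with a smooth real function whose local branches $f_i$, the *strands*, are never tangent to each other.

A *filtration* of a local system $V$ on $S^1$ by a front is a filtration of every stalk that is locally of the form $F_{\le c}=\bigoplus_{f_i(\theta)\le c}V_i$. Its graded pieces form a local system $\operatorname{gr}V$ on the covering.

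For a generic front this is a flag that is constant between crossings. At a crossing one member of the flag changes. In the relevant two-step subquotient $W$, it changes from $A$ to $B$ with $W=A\oplus B$. The graded pieces are transported by $A\cong W/B$ and $W/A\cong B$.

We write a local system as $(V,g)$, where $g$ is the monodromy for decreasing $\theta$. Flags then satisfy $F_{\theta+2\pi}=gF_\theta$.

Two standard facts hold over any field and in families; see [B2] and [STWZ].

- **Isotopy.** An isotopy of fronts gives an equivalence of the categories of filtered local systems. It preserves $V$ and $\operatorname{gr}V$.
- **Cabling.** Put a second front $f'$ on a component of a front $f$, and replace that component by $f+\epsilon f'$ for small $\epsilon$. A filtration by the result is a filtration by $f$ together with a filtration of the corresponding graded local system by $f'$.

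Both follow by cutting $S^1$ into intervals on which any two strands cross at most once. On such an interval, by the Bruhat decomposition for reduced words, a filtration is just a pair of end flags with a common splitting indexed by the strands.

### Expressions

An *expression* describes a category of pairs $(V,g)$ with extra structure. Morphisms are the linear maps that preserve everything. Expressions are built as follows.

- $[t]$ requires $g$ to be the scalar $t$.
- $H$ is a presentation $g=uvu^{-1}v^{-1}$.
- $x*y$ is a factorisation $g=g'g''$, with an $x$-structure on $(V,g')$ and a $y$-structure on $(V,g'')$. We write $tx$ for $[t]*x$.
- $B_s(x,y)$, for $s=k/n>0$, is a filtration by a front with two components: a constant $\kappa\in(-1,1)$, and $\cos s\theta$ on $\mathbb R/2\pi n\mathbb Z$. The two graded local systems carry an $x$-structure and a $y$-structure respectively. By isotopy we take $\kappa$ generic and close to $1$.
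- $B_0(x,[t])$ is a subspace on which $g=t$, with an $x$-structure on the quotient. Its front consists of two constants, the lower one carrying $[t]$. Here $n=1$.

An object has a *rank vector* in a lattice with a rank function. We set $L([t])=L(H)=\mathbb Z$. The lattice $L(x*y)\subset L(x)\oplus L(y)$ consists of the pairs of equal rank. Finally $L(B_s(x,y))=L(x)\oplus L(y)$, with rank $\operatorname{rk}_x+n\operatorname{rk}_y$.

The determinant of $g$ is the value on the rank vector of a character $\det$. In the four cases this character is
$$t^{\rm rk},\qquad1,\qquad{\det}_x{\det}_y,\qquad(-1)^{(n-1)\operatorname{rk}_y}{\det}_x{\det}_y .$$
The last formula holds because $\det V\cong\det(\operatorname{gr}V)$ as local systems on $S^1$.

Attach to a leg the expression $B_0(\cdots B_0([\zeta_d],[\zeta_{d-1}])\cdots,[\zeta_1])$. It describes flags
$$0=A_0\subset\dots\subset A_d=V,\qquad(g-\zeta_i)A_i\subset A_{i-1}.$$
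Always $A_i\subset\ker\prod_{j\le i}(g-\zeta_j)$. We call the flag *canonical* if equality holds for all $i$.

Attach to (1.1) the expression $x_M=B_s(x_{M'},x_{M''})$. With one factor $H$ for each handle of $X$, put
$$\mathcal C=H*\dots*H*x_{M_1}*\dots*x_{M_r}.$$
Its lattice and character are the $L$ and $\det$ of §1. An object is *closed* if $g=1$.

**Lemma 6.** *The category of closed $\mathcal C$-objects is equivalent to that of connections with the given exponential factors, of arbitrary multiplicities, together with leg flags on their formal monodromies. Connections with formal types $M_j$ correspond to closed objects of rank vector $\alpha$ with canonical flags.*

Here we include the factors of multiplicity zero that belong to zero legs.

*Proof.* The Riemann–Hilbert theorem of Deligne and Malgrange identifies connections with local systems carrying a filtration at each puncture; see [Mal, Ch. IV] and [STWZ, §3.3]. The front is $\operatorname{Re}f(\rho e^{-i\theta})$, where $f$ runs over the exponential factors and $\rho$ is small. The graded local system is the formal type.

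In (1.1), move $a$ to infinity along a path that avoids $0$ and the finitely many coefficients of $z^{-s}$ in $M'$, with their conjugates. The differences of exponential factors that involve $a$ then have leading coefficients bounded away from $0$. So for small $\rho$ this is an isotopy.

After rescaling, the result is the front of $B_s$, cabled by the fronts of $M'$ and $M''$. Induction gives the first statement. The second holds because the ranks of the partial products $\prod_{j\le i}(h-\zeta_j)$ determine the conjugacy class of $h$. ∎

## 5. Unfolding

**Lemma 7.** *Let $A,C\subset W$. A common complement $B$ induces isomorphisms $u:A\to C$ and $v:W/A\to W/C$. A pair of isomorphisms $(u,v)$ arises in this way if and only if:*

1. *$u=1$ on $A\cap C$;*
2. *$v$ induces the identity on $W/(A+C)$;*
3. *$v(ua+A)=-a+C$ for all $a\in A$.*

*The possible $B$ then form an affine space of dimension $\dim(A\cap C)\cdot\dim W/(A+C)$.*

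*Proof.* Necessity is direct; for (3), note that $ua-a\in B$.

Conversely, let $P$ be the kernel of $w\mapsto v(w+A)-(w+C)$. By (2) this map has image $(A+C)/C$. Also $P\cap A=P\cap C=A\cap C$. By (3), $P$ contains $(u-1)A$, and by (1) this subspace meets $A\cap C$ trivially.

The required $B$ are exactly the complements of $A\cap C$ in $P$ that contain $(u-1)A$. Finally, $P/((u-1)A+A\cap C)$ has the same dimension as $W/(A+C)$. ∎

**Proposition 8.** *For every nonzero scalar $t$ there are fully faithful functors, preserving $(V,g)$,*
$$B_c(x,y)\hookrightarrow B_0(y,[t])*B_{c-1}(t^{-1}x,[1])\qquad(c\in\mathbb Z_{\geq1}), \tag{I}$$
$$B_s(x,y)\hookrightarrow B_{s''}\big(B_{s'}(x,[t]),\,-t^{-1}y\big)\qquad(s\notin\mathbb Z). \tag{F}$$
*Here $s'=k'/n'$ and $s''=k''/n''$ are the Farey parents of $s=k/n$, so that $k=k'+k''$, $n=n'+n''$ and $k''n'-k'n''=1$. In each case the image consists of the objects for which a natural map $\phi$, whose target is the space of $y$, is bijective.*

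*Proof of (I).* An object on the right consists of the following.

- A factorisation $g=g_2g_1$.
- A subspace $B$ on which $g_2=t$, with a $y$-structure on $(V/B,g_2)$.
- Subspaces $A_0,\dots,A_{2c-2}=g_1A_0$, consecutive ones being complementary. The strand of $A_0$ carries $[1]$, and the other strand carries $t^{-1}x$.

Put $A=A_{2c-2}$ and $C=g_2A=gA_0$. Let $\phi:A\to V/B$ be the projection.

If $\phi$ is bijective, then $A_0,\dots,A,B,C$ is a filtration of $(V,g)$ by the front of $B_c$. The two graded monodromies are the old ones multiplied by $g_2|_{V/B}$ and by $t$. So they carry $y$ and $x$.

Conversely, given such a filtration, let $\vartheta:A_0\to A$ be the transport. We recover $g_2$ uniquely by setting $g_2=t$ on $B$ and $g_2=g\vartheta^{-1}$ on $A$.

*Proof of (F).* On the torus with coordinates $(\theta,\varphi)$, take closed lines $\ell',\ell''$ of slopes $s',s''$. They meet in exactly one point. Place that point at $\varphi=\pi-\epsilon$, with $\epsilon>0$ small.

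Let $\Phi$ be the front given by $\cos\varphi$ on $\ell'\sqcup\ell''$, together with the constant $\kappa$. Multiply the functions on $\ell'$ and the constant by $\rho\in(0,1)$. Their jets $(f,f')$ then lie strictly inside the ellipse $f^2+(f'/s'')^2=1$, on which the jets of $\ell''$ lie. Letting $\rho$ decrease from $1$ is therefore an isotopy from $\Phi$ to the cable on the right of (F).

The intersection point gives a crossing of the two lowest strands of $\Phi$. They cross again after an interval of length $2\epsilon/(s'+s'')$. Along this *bigon*, the second member $W$ of the flag is constant, and the first member runs through $A,B,C$. The subspaces $A$ and $C$ belong to $\ell'$. Let $\phi:A\to W/C$ be the projection.

When $\phi$ is bijective, the passage from $A$ to $C$ is a single crossing. Deleting the first crossing of the bigon amounts to smoothing $\ell'\cup\ell''$ to an embedded curve of class $(n,k)$.

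A lift of this curve is the graph of a nondecreasing function $\varphi(\theta)$ with $\varphi(\theta)-s\theta$ periodic. For integers $(i,j)\notin\mathbb Z(n,k)$, the function $\varphi(\theta+2\pi i)-\varphi(\theta)-2\pi j$ never vanishes. So it has the sign of its mean $2\pi(is-j)$. Linear interpolation between $\varphi(\theta)$ and $s\theta$ therefore keeps the curve embedded, and it makes $\varphi'$ positive. This gives an isotopy to the front of $B_s$.

By Lemma 7, the choice of $B$ is the choice of an arbitrary isomorphism $u:A\to C$. Under $W/A\cong C$ and $W/C\cong A$ we have $v=-u^{-1}$. Hence the graded monodromy of the smoothed curve is $-1$ times the product of those of $\ell'$ and $\ell''$. Requiring the monodromy of $\ell'$ to be $t$ determines $u$ uniquely. The monodromy of $\ell''$ is then $-t^{-1}$ times that of the smoothed curve, as required. ∎

Apply these moves inside $\mathcal C$ until no $B_s$ with $s>0$ remains. This terminates, since (F) lowers denominators and (I) lowers integer slopes. Over $\mathbb C$, choose each new $t$ transcendental over all earlier scalars.

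In each move, the old lattice is the kernel in the new one of the linear form $e=\dim(\text{source of }\phi)-\dim(\text{target of }\phi)$. The new character is $t^{e}$ times a character independent of $t$, and it restricts to the old character. Hence **the kernel of $\det$ does not change**.

The final expression defines a quiver. Each $B_0(x,[t])$ gives an edge to a new vertex carrying $x$, and each $H$ gives a loop.

This quiver is $Q$. Indeed, (I) turns $B_c$ into one step of a path with $c$ teeth. Move (F) concatenates the combs of $s'$ and $s''$. The result is the comb of $s$, because the triangle with vertices $(0,0),(n',k'),(n,k)$ contains no other lattice point.

A $B_0(x,[t])$-structure is a surjection $b:V\to V'$ together with a map $a$ such that $g=t(1+ab)$, and an $x$-structure for $t(1+ba)$. A loop with $b$ invertible gives $(1+ab)(1+ba)^{-1}=ubu^{-1}b^{-1}$, where $u=1+ab$.

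So the closed objects of the final expression are the $\Lambda^\xi$-modules with all $b$ surjective, where $\xi=\det^{-1}$. We have obtained a fully faithful functor
$$\{\text{closed $\mathcal C$-objects}\}\hookrightarrow\{\Lambda^\xi\text{-modules}\}. \tag{5.1}$$
It is an open embedding for each dimension vector in $L$, and $\Sigma_\xi=\Sigma(\ker\det)$.

**Lemma 9.** *A closed $\mathcal C$-object gives a simple module if and only if its connection is irreducible and its leg flags are canonical.*

*Proof.* Suppose the module is simple. Any nonzero quotient connection, with its canonical flags, receives a nonzero morphism from our object. This morphism must be injective at every vertex. So the connection is irreducible. Taking the quotient to be the connection itself shows that the flags are canonical.

Conversely, let $E$ be the module of an irreducible connection with canonical flags, and let $F$ be a nonzero quotient module. All maps $b$ of $F$ are surjective. Its dimension vector lies in $\ker\xi\subset L$, so the source and target of each $\phi$ have equal dimension.

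Undo the moves one at a time. The target of each $\phi$ is a vertex space, on which $E\to F$ is surjective. Since $\phi$ is surjective for $E$, it is surjective for $F$, hence bijective.

Thus $E\to F$ comes from a nonzero surjection of connections, which must be an isomorphism. The flags of $E$ are maximal, so they agree with those of $F$. Hence $E\cong F$. ∎

## 6. Non-emptiness

We must show that the open set (5.1) is non-empty when $\alpha\in\ker\det$ is a root. Write $\mathcal C_\beta$ for the groupoid of closed objects of rank vector $\beta$.

### Generic scalars

For each move we define a category $\mathcal Y$ by forgetting part of the data on its right-hand side.

- In (I), keep $g$ and all the subspaces. Remember $g_2$ only modulo $\mathfrak n=\operatorname{Hom}(V/(A+B),A\cap B)$. Since $A\cap B=C\cap B$, adding an element of $\mathfrak n$ to $g_2$ changes none of the graded maps. An endomorphism $\psi$ is now only required to satisfy $[\psi,g_2]\in\mathfrak n$, and to preserve everything else.
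- In (F), use the front $\Phi$. Forget $B$, but remember $(u,v)$.

Over $\mathbb F_q$, if $\phi$ is square of corank $j$, an object of $\mathcal Y$ has exactly $q^{j^2}$ lifts. For (F) this is Lemma 7.

Say that a category has the *image property* if, for every endomorphism $\psi$ of an object $(V,g,\dots)$, the pair $(\psi V,g)$ underlies some object. This is clear for $[t]$ and $H$.

**Lemma 10.** *If $x$ and $y$ have the image property, so do $x*y$, $B_0(x,[t])$, $B_s(x,y)$ and the two categories $\mathcal Y$.*

*Proof.* The first two cases are immediate. In the others, put $J=\psi V$ and intersect all flags with $J$.

*The case $B_s$.* We have $\operatorname{im}(\operatorname{gr}\psi)\subset\operatorname{gr}J$, with equality in the top position. Moreover $\operatorname{im}(\operatorname{gr}\psi)$ is preserved by transport.

Traverse a crossing in either direction. On the strand that goes up, transport maps $\operatorname{gr}J$ into $\operatorname{gr}J$. This inclusion is an equality exactly when $J$ satisfies the crossing condition, and then transport preserves $\operatorname{gr}J$ on both strands.

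Follow a nonconstant strand in the direction in which it increases. It meets only decreasing or constant strands, so it goes up at every crossing until it reaches the top. Hence $\operatorname{gr}J=\operatorname{im}(\operatorname{gr}\psi)$ on every nonconstant strand.

Every crossing involves such a strand, so $J$ satisfies all the crossing conditions. The strand $\kappa$ is on top somewhere, so the equality holds there too. Now apply the image property of $x$ and $y$.

*The case $\mathcal Y$ for (F).* The two strands of the bigon have their minima inside it or just after it, with no further crossing in between, unless the strand is constant. So outside the bigon every point of a nonconstant strand can still be followed to the top, going up at each crossing and avoiding the bigon.

The previous argument gives all the crossing conditions outside the bigon. It also gives $\operatorname{gr}J=\operatorname{im}(\operatorname{gr}\psi)$, except possibly on $\ell'$ when $s'=0$.

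It follows that $v$ preserves $\operatorname{gr}J$, and so does $u$ if $s'>0$. If $s'=0$, then $C=gA$ and $u$ is a scalar multiple of $g|_A$. So again $u(A\cap J)=C\cap J$.

Conditions (1) and (3) of Lemma 7 pass to the subspace $W\cap J$. Condition (2) passes to it because $W\cap J=\psi W+A\cap J$ and $\psi$ commutes with $v$. The monodromy on $\ell'$ is still the scalar $t$. Thus $J$ underlies an object.

*The case $\mathcal Y$ for (I).* If $c\ge2$, each $A_i$ and $C$ has a $\psi$-stable complement. So $A_i\cap J=\psi A_i$ and $C\cap J=\psi C$, and consecutive $A_i\cap J$ are complementary. Since $[\psi,g_2]$ kills $A$, we get $g_2(A\cap J)=C\cap J$. If $c=1$, this last equality holds because $g_2=g$ on $A$.

Next, $g_2J\subset J+A\cap B$, and $g_2$ maps $J_0=A\cap J+B\cap J$ into $J$. Correct $g_2$ on a complement of $J_0$ in $J$ by a map to $A\cap B$, so as to obtain $g_2':J\to J$.

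The maps induced by $g_2'$ on
$$B\cap J,\quad J/(B\cap J),\quad A\cap J\to C\cap J,\quad J/(A\cap J)\to J/(C\cap J)$$
are restrictions of those induced by $g_2$. In particular $g_2'$ is invertible. Put $g_1'=g_2'^{-1}g$.

Both scalar conditions are inherited. The spaces $J/(B\cap J)$ and $J/(A\cap J)$ are the images of $\psi$ on the spaces of $y$ and $x$. So $J$ underlies an object. ∎

**Proposition 11.** *Let $\beta\in L$ be a positive root proportional to $\alpha$. Replace the scalars of $\mathcal C$ by complex numbers for which $\ker\det=\mathbb Z\beta$. After specialisation, $\#\mathcal C_\beta\equiv-1$ modulo the characteristic. In particular $\#\mathcal C_\beta\neq0$.*

*Proof.* Objects of rank at most $\operatorname{rk}\beta$ have only finitely many rank vectors. So we can specialise in such a way that no expression in the unfolding has a closed object of rank strictly between $0$ and $\operatorname{rk}\beta$, and $\xi$ is generic for $\beta$. By (2.2) and $P_\beta(0)=1$, we have $\#\mathfrak M_\beta\equiv-1$.

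First forget all the maps $a$ of a module, remembering the triples $(b,1+ab,1+ba)$. The conditions of Lemma 3 pass to the image of an endomorphism, since the image is both a subobject and a quotient. So that image lifts to a module.

By genericity, every nonzero endomorphism is therefore invertible. The endomorphism ring is a finite field, and the automorphism group has order prime to $q$. The number of lifts is a power of $q$, and it is $1$ exactly when every $b$ has maximal rank. As $\beta$ is proportional to $\alpha$, maximal rank means surjective. So the count for the final expression is also $\equiv-1$.

Now consider one move $\mathcal C'\hookrightarrow\mathcal C''$ of the unfolding. Replace the right-hand side of the move, inside $\mathcal C''$, by $\mathcal Y$. By Lemma 10 the resulting category has the image property. So its closed objects $Y$ of rank vector $\beta$ again have automorphism groups of order prime to $q$. With $j(Y)$ the corank of $\phi$,
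$$\#\mathcal C''_\beta=\sum_Y\frac{q^{j(Y)^2}}{|\mathrm{Aut}\,Y|}\equiv\sum_{j(Y)=0}\frac1{|\mathrm{Aut}\,Y|}=\#\mathcal C'_\beta .$$
Induction on the number of moves finishes the proof. ∎

### Arbitrary scalars

**Proposition 12.** *Consider the expression $\mathcal C$ over $\mathbb F_q$, with variable scalars. There are half-integers $e(\gamma)$, independent of the scalars and with $e(0)=0$, such that*
$$Z_{\mathcal C}=\sum_\gamma q^{e(\gamma)}\#\mathcal C_\gamma\,T^\gamma$$
*has the following property. If $\beta$ is a multiple of the primitive vector $\beta_0$, then $[T^\beta]\log Z_{\mathcal C}$ depends on the scalars only through $\det\beta_0$.*

*Proof.* For an expression $x$ and $\chi\in\operatorname{Irr}G_n$, put
$$\hat x(\chi)=\sum_{E}q^{e_x(\gamma_E)}\frac{\chi(g_E)}{|\mathrm{Aut}\,E|}T^{\gamma_E}.$$
The sum is over the $x$-objects $E$ of rank $n$, and $\gamma_E$ is the rank vector. We show by induction that the exponents $e_x$ can be chosen so that:

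- **(a)** $\hat x(\chi)=\prod_c\hat x(\chi_c)$.
- **(b)** $\hat x(\chi_c)$ is a linear combination of terms $\omega_c(\det\gamma)T^{d_c\gamma}$, with coefficients independent of the scalars.

With suitable exponents, the Frobenius formulas read
$$\widehat{[t]}(\chi)=D(\chi)\omega_\chi(t)T^n,\qquad\hat H(\chi)=T^n/D(\chi),\qquad\widehat{x*y}=\hat x\,\hat y/D .$$
These satisfy (a) and (b).

For $B_s(x,y)$, regard representations of the $G_n$ as functors on vector spaces and their isomorphisms. Then $(\rho\circ\sigma)(V)=\bigoplus_{A\subset V}\rho(A)\otimes\sigma(V/A)$. By Joyal and Street [JS], summing the transports over all complements of $A$ defines a braiding $\rho\circ\sigma\to\sigma\circ\rho$.

Let $R$ be the composite of these braidings along the front. It acts on the product $\Pi$ of one copy of $\rho$, for the constant strand, and one copy of $\sigma$ for each other strand. By construction, $\operatorname{tr}(g^{-1}R\mid\Pi)$ is the sum of $\rho(h_x^{-1})\sigma(h_y^{-1})$ over all filtrations of $(V,g)$, where $h_x,h_y$ are the graded monodromies.

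Expand the numbers of $x$-structures and $y$-structures in irreducible characters. This gives
$$\widehat{B_s(x,y)}(\chi)=\sum_{\rho,\sigma}\hat x(\rho)\,\hat y(\sigma)\operatorname{tr}\big(R\mid\operatorname{Hom}(\chi,\Pi)\big).$$

Rescale the braiding of ranks $m,m'$ by $q^{-mm'/2}$. This only changes the exponents. For distinct cuspidals $c,c'$, the product $c\circ c'$ is irreducible, so the double braiding is a scalar. Its diagonal blocks count the $q^{d_cd_{c'}}$ complements of a subspace. After rescaling, this scalar is $1$.

By naturality and the hexagon axioms, the double braiding is then trivial between any two representations with disjoint cuspidal supports. So the decomposition over cuspidals is a decomposition of braided categories. The trace of $R$ is therefore the product of the traces for $(\chi_c,\rho_c,\sigma_c)$. This proves (a) and (b).

Finally, Fourier inversion at $g=1$ gives
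$$Z_{\mathcal C}=\sum_\chi D(\chi)\hat{\mathcal C}(\chi)=\prod_cZ_c ,$$
where $Z_c$ is the sum over the characters belonging to $c$. By (b), the coefficient of $T^\beta$ in $\log Z_c$ vanishes unless $\beta/d_c\in L$. In that case it is a constant times $\omega_c(\det(\beta/d_c))$, and $\beta/d_c$ is a multiple of $\beta_0$. ∎

**Proposition 13.** *If $\alpha$ is a root and $\det\alpha=1$, then $\mathcal C_\alpha$ is non-empty over $\mathbb C$.*

*Proof.* Let $\beta_0$ be the primitive vector on the ray of $\alpha$. Let $l$ be the order of $\det\beta_0$, and put $\beta=l\beta_0$. Then $\alpha$ is a multiple of $\beta$.

The vector $\beta$ is a root. Indeed, if $\beta\ne\alpha$, then $\alpha$ is divisible and hence imaginary, so every lattice point on its ray is a root. By taking direct sums, it suffices to show that $\mathcal C_\beta$ is non-empty.

Suppose it is empty. The ranks of the scalar terms embed $L$ in a free abelian group. Since $\mathbb C^\times$ is divisible, changing the scalars realises every character of $L$. Choose new scalars with the same value of $\det\beta_0$ and with $\ker\det=\mathbb Z\beta$. Specialise both choices of scalars together, keeping $\mathcal C_\beta$ empty for the original ones.

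For the original scalars, $\beta$ is not a sum of rank vectors of closed objects, since a direct sum would lie in $\mathcal C_\beta$. So $[T^\beta]\log Z_{\mathcal C}=0$.

For the new scalars, genericity makes this coefficient equal to $q^{e(\beta)}\#\mathcal C_\beta$. It is nonzero by Proposition 11. This contradicts Proposition 12. ∎

## 7. Conclusion

**Proof of Theorem 1.** By Lemmas 6 and 9, the irreducible connections with the given formal types are the simple $\Lambda^\xi$-modules of dimension vector $\alpha$ in the open set (5.1). If one exists, Theorem 2 gives $\alpha\in\Sigma_\xi=\Sigma(\ker\det)$.

Conversely, let $\alpha\in\Sigma(\ker\det)$. By Theorem 2, $\mathrm{Rep}_\alpha$ is irreducible and its simple locus is non-empty. By Proposition 13, the open set (5.1) is non-empty. So the two open sets meet.

The solutions thus form a non-empty open subset of the moduli space of simple modules. By (C4) and Theorem 2, that space is smooth and irreducible of dimension $2p(\alpha)$. ∎

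**Corollary 14.** *Let $X=\mathbb P^1$, with one singular point and unramified exponential factors $f_i$. Let $Q^\flat$ consist of the legs of the formal monodromies, with the bases of legs $i\ne j$ joined by $\deg(f_i-f_j)-1$ edges. Then Theorem 1 holds with $Q^\flat$ and its full root lattice in place of $Q$ and $L$.*

When all $\deg f_i\le2$, the graphs $Q^\flat$ are Boalch's simply-laced supernova graphs, and the corollary is his conjecture [B1, Conjecture 11.4].

*Proof.* We use an argument of Wiedemann [W]. In any quiver, take a loop-free vertex $v$ and some arrows $v\to w_i$. *Eliminate* $v$ by deleting it and replacing each other edge between $v$ and a vertex $u$ by edges between every $w_i$ and $u$.

Let $\gamma>0$ satisfy $\gamma_v=\sum\gamma_{w_i}$. Elimination preserves $p(\gamma)$. We claim that it also preserves the property of being a root.

Representations of the new quiver are those of the old one for which $V_v\to\bigoplus V_{w_i}$ is invertible. If this map has corank $j>0$ for an absolutely indecomposable representation, insert its image as an extra vertex. The result is absolutely indecomposable, and $p$ has dropped by $j^2$.

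By Kac [K], the number of absolutely indecomposable representations over $\mathbb F_q$ is a monic polynomial of degree $p$ for a root, and zero otherwise. So the representations with $j>0$ cannot account for the leading term, and the claim follows.

In our case every comb has $n=1$. Work outwards from the base of $Q$. Eliminate $v_1$ using its edges to the bases of $M'$ and $M''$. Then eliminate each of the other $k-1$ teeth using its edge to the base of $M''$. This leaves $k-1$ edges between those two bases.

Factors $f_i,f_j$ separated at this comb have $\deg(f_i-f_j)=k$. So, after discarding the zero legs, the process ends with $Q^\flat$. The relations used in the eliminations are exactly those that define $L$. ∎
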